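\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Heis}{Heis}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Torelli}{\mathcal{I}}
\newcommand{\BI}{\mathcal{BI}}
\newcommand{\Moduli}{\mathcal{M}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\SpLie}{\mathfrak{sp}}
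\newcommand{\SlLie}{\mathfrak{sl}}

\title{The first cohomology of the moduli space of genus two curves with level structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We calculate the first cohomology of the level $L$ subgroup of the genus $2$ mapping class group, for every $L$ and with coefficients in every algebraic representation of the symplectic group. Although the Torelli group is free of infinite rank, the answer depends only on $\gcd(L,12)$. The first Betti number is at most $153$, and it vanishes exactly when $L$ is prime to $6$. We deduce that the genus $2$ modular units of all levels form a group of finite rank modulo constants. We also calculate the first Betti numbers of the level $m$ braid groups on five and six strands. These are bounded, contrary to a conjecture of Kordek and Margalit.
\end{abstract}

\section{Introduction}

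Let $\Mod_g$ be the mapping class group of a closed oriented surface $\Sigma_g$ of genus $g$. The kernels of its actions on $\HH_1(\Sigma_g;\Z)$ and $\HH_1(\Sigma_g;\Z/L)$ are the {\em Torelli group} $\Torelli_g$ and the {\em level $L$ subgroup} $\Mod_g(L)$. The latter is the orbifold fundamental group of the moduli space $\Moduli_g(L)$ of curves with level $L$ structures. For $g \geq 3$, Hain \cite{HainTorelli} calculated $\HH^1(\Mod_g(L);V)$ for all $L$ and all algebraic representations $V$ of $\Sp_{2g}$. The answer is independent of $L$, and the first Betti number $b_1(\Mod_g(L))$ is zero. His proof rests on Johnson's calculation of the finitely generated group $\HH_1(\Torelli_g;\Z)$.

\paragraph{Genus two.}
Mess \cite{Mess} proved that $\Torelli_2$ is free of infinite rank, and the vanishing theorem fails in genus $2$. Indeed, McCarthy \cite{McCarthy} showed that $b_1(\Mod_2(L)) > 0$ whenever $L$ is divisible by $2$ or $3$. The exact value is known for a few small levels. It is classical for $L=2$, it can be extracted from the geometry of the Burkhardt quartic for $L=3$ (see \cite{HoffmanWeintraub}), and Kordek and Margalit \cite{KordekMargalit} calculated it for $L=4$. Our first theorem gives it for all $L$.

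\begin{maintheorem}[First Betti numbers]
\label{theorem:betti}
For $L \geq 1$, the first Betti number of $\Mod_2(L)$ is as follows.
$$\begin{array}{c|cccccc}
\gcd(L,12) & 1 & 2 & 3 & 4 & 6 & 12\\ \hline
b_1(\Mod_2(L)) & 0 & 9 & 24 & 54 & 108 & 153
\end{array}$$
Every finite-index subgroup $\Gamma < \Mod_2$ containing $\Torelli_2$ satisfies $b_1(\Gamma) \leq 153$.
\end{maintheorem}

\noindent
In particular, McCarthy's sufficient condition is also necessary.

\begin{remark}
The hypothesis $\Torelli_2 < \Gamma$ is needed. Korkmaz \cite{Korkmaz} obtained finite-index subgroups with arbitrarily large $b_1$ by pulling back subgroups along a surjection from $\Mod_2(2)$ to the free group $F_2$. A remark in \cite[\S 3]{Korkmaz} states without proof that such subgroups can be chosen to contain $\Torelli_2$. Theorem \ref{theorem:betti} shows that they cannot. For that construction one can also see this directly, since the image of $\Torelli_2$ in $F_2$ contains the squares of the three peripheral elements and so has finite index.
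\end{remark}

\paragraph{Twisted coefficients.}
Theorem \ref{theorem:betti} comes from a description of the cohomology as an eigenspace. Set $H = \HH_1(\Sigma_2;\Z)$, with intersection form $\omega$. Let $\PP(L)$ be the set of {\em lines} in $H/L$, that is, direct summands isomorphic to $\Z/L$. Call two lines $[a]$ and $[b]$ {\em adjacent} if $\omega(a,b)=0$ and $a,b$ are linearly independent modulo each prime dividing $L$. Let $\Av_L$ be the operator on functions $\PP(L) \to \C$ that averages over adjacent lines. Finally, let $V_l$ be the irreducible representation of $\Sp_4(\C)$ indexed by the partition $(l,l)$. The dimensions of $V_0$, $V_1$ and $V_2$ are $1$, $5$ and $14$.

\begin{maintheorem}[Twisted first cohomology]
\label{theorem:twisted}
Fix $L \geq 1$, and let $V$ be an irreducible algebraic representation of $\Sp_4(\C)$. If $V$ is not one of the $V_l$, then $\HH^1(\Mod_2(L);V)=0$. For $l \geq 0$, there is an isomorphism of $\Sp_4(\Z/L)$-modules
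$$\HH^1(\Mod_2(L);V_l) \cong \ker\Big(\Av_L - (-1)^l\, \frac{(l+1)(l+2)}{12}\Big).$$
This module is as follows.
\begin{itemize}
\item For $l=0$, it is a direct sum of modules $W_9$, $W_{24}$, $W_{45}$ and $W_{75}$, which are present exactly when $L$ is divisible by $2$, $3$, $4$ and $6$, respectively.
\item For $l=1$, it is a module $W_5$ if $L$ is even and is $0$ if $L$ is odd.
\item For $l=2$, it is $\C$. For $l \geq 3$, it is $0$.
\end{itemize}
\end{maintheorem}

\noindent
The module $W_d$ has dimension $d$ and is defined in \S \ref{section:largeeigenvalues}.

\begin{remark}
The case $L=1$ is due to Watanabe \cite{Watanabe}. His proof uses a nonvanishing theorem of Petersen \cite{Petersen}, which comes from Eisenstein cohomology and central values of $L$-functions. Our vanishing argument does not use that theorem. Classes with coefficients in $V_1$ at level $2$ arise from Collino's cycles and were studied by Luo and Watanabe \cite{LuoWatanabeCollino}.
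\end{remark}

\paragraph{Relative completions and modular units.}
Let $\Gamma < \Mod_2$ be a finite-index subgroup containing $\Torelli_2$. Denote by $\mathfrak{u}_{\Gamma}$ the Lie algebra of the prounipotent radical of the completion of $\Gamma$ relative to $\Gamma \to \Sp_4(\Q)$ (see \cite{HainInfinitesimal}). Watanabe \cite{Watanabe} proved that it is finitely generated when $\Gamma = \Mod_2$.

\begin{maincorollary}
\label{corollary:completion}
For every such $\Gamma$, the Lie algebra $\mathfrak{u}_{\Gamma}$ is topologically generated by $192$ elements. This number is optimal for $\Gamma = \Mod_2(12)$.
\end{maincorollary}

In genus $1$, the rank of the group of modular units of level $L$ tends to infinity with $L$ (see \cite{KubertLang}). The analogous objects in genus $2$ are the invertible regular functions on $\Moduli_2(L)$. They are the Siegel modular functions whose zeros and poles lie on the locus of products of elliptic curves. Cl\'ery and Gritsenko \cite{CleryGritsenko} classified, for groups of Hecke type, the modular forms whose divisor is the orbit of the diagonal with multiplicity one. The following allows all levels and all multiplicities.

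\begin{maincorollary}
\label{corollary:units}
For $L \geq 3$, the group $\mathcal{O}(\Moduli_2(L))^{\times}/\C^{\times}$ is free abelian of rank $b_1(\Mod_2(L))$. Every unit on $\Moduli_2(L)$ has a positive power that is invariant under $\Mod_2(12)$.
\end{maincorollary}

\paragraph{Braid groups.}
The {\em level $m$ braid group} $B_n[m]$ is the kernel of the unreduced Burau representation of $B_n$, evaluated at $t=-1$ and reduced modulo $m$. The integral kernel is denoted $\BI_n$. Kordek and Margalit \cite{KordekMargalit} proved that
\begin{equation}
\label{eqn:km}
b_1(B_n[4]) = 3\binom{n}{4} + 3\binom{n}{3} + \binom{n}{2},
\end{equation}
and conjectured that for each $n \geq 4$ the numbers $b_1(B_n[m])$ are unbounded \cite[Conjecture 2.13]{KordekMargalit}. Luo and Watanabe \cite{LuoWatanabeFinite} recently showed that $\HH_1(\BI_n;\Z)$ is finitely generated for $n \geq 7$, and concluded that the conjecture fails for odd $n \geq 7$. That approach is not available for $n=5,6$, where $\HH_1(\BI_n;\Q)$ is infinite-dimensional. The conjecture nevertheless fails in these cases too.

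\begin{maintheorem}[Braid groups on five and six strands]
\label{theorem:braid}
For $m \geq 1$, the first Betti numbers of $B_5[m]$ and $B_6[m]$ are as follows.
$$\begin{array}{c|cccccc}
\gcd(m,12) & 1 & 2 & 3 & 4 & 6 & 12\\ \hline
b_1(B_5[m]) & 1 & 10 & 40 & 55 & 109 & 154\\
b_1(B_6[m]) & 1 & 15 & 105 & 120 & 194 & 299
\end{array}$$
\end{maintheorem}

\noindent
Together with \cite{LuoWatanabeFinite}, this shows that the conjecture holds only for $n=4$ (see the remark at the end of \S \ref{section:six}).

\paragraph{Outline of paper and remarks.}
After some preliminaries in \S \ref{section:preliminaries}, we calculate the spectrum of $\Av_L$ in \S \ref{section:spectrum}. In \S \ref{section:twists}, we evaluate a cohomology class on powers of nonseparating Dehn twists and prove that the resulting function is an eigenfunction of $\Av_L$. We realize all the eigenfunctions in \S \ref{section:proofs} and treat braid groups in \S \ref{section:braid}.

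Restricting to the Torelli group by means of the $5$-term exact sequence is how Hain \cite{HainTorelli} and, integrally, Putman \cite{PutmanPicard} treat higher genus. The idea of studying a power of a twist inside its centralizer is due to Putman \cite{PutmanNote} and Bridson \cite{Bridson}, who showed that such powers vanish in the rational abelianization of any finite-index subgroup when $g \geq 3$. Deducing vanishing from the spectrum of a finite geometry is in the spirit of Garland \cite{Garland}.

\paragraph{Notation.}
Cohomology has coefficients in $\C$ unless others are indicated, and $\Fun(X)$ is the space of complex functions on $X$. We write $T_{\alpha}$ for the Dehn twist about $\alpha$, and $[g,h] = ghg^{-1}h^{-1}$ for the commutator of two group elements.

\section{Preliminaries}
\label{section:preliminaries}

\subsection{Group cohomology}

Let $G$ be a group and $V$ a complex representation of $G$. We represent classes in $\HH^1(G;V)$ by cocycles $c : G \to V$, which satisfy $c(gh) = c(g) + g\,c(h)$. If $g$ and $h$ commute, then
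\begin{equation}
\label{eqn:commute}
(g-1)\,c(h) = (h-1)\,c(g).
\end{equation}
If $g$ acts trivially on $V$, then $c(g)$ depends only on the class of $c$.

If $\Gamma$ is a normal subgroup of $G$, then $G$ acts on $\HH^1(\Gamma;V)$ by $(g \cdot c)(\gamma) = g\,c(g^{-1}\gamma g)$. When $\Gamma$ has finite index, restriction identifies $\HH^1(G;V)$ with the invariants of this action \cite[\S III.10]{Brown}.

\subsection{The symplectic group}
\label{section:symplectic}

Write $\Sp_4(\Z,L)$ for the principal congruence subgroup of $\Sp(H) = \Sp_4(\Z)$. Two primitive vectors of $H$ lie in the same $\Sp_4(\Z,L)$-orbit exactly when they agree modulo $L$. We will use the following two theorems.

\begin{theorem}[{Bass-Milnor-Serre, \cite{BassMilnorSerre}}]
\label{theorem:csp}
Every finite-index subgroup of $\Sp_4(\Z)$ contains some $\Sp_4(\Z,L)$.
\end{theorem}

\begin{theorem}[{Raghunathan, \cite{Raghunathan}; see \cite[Theorem 3.2]{HainInfinitesimal}}]
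\label{theorem:raghunathan}
If $G < \Sp_4(\Z)$ has finite index and $V$ is an algebraic representation of $\Sp_4(\C)$, then $\HH^1(G;V)=0$.
\end{theorem}

By a {\em plane} we mean a $2$-dimensional subspace $U \subset H_{\C}$ on which $\omega$ is nondegenerate. Let $Q$ be the $5$-dimensional quadratic space of traceless $\omega$-self-adjoint endomorphisms of $H_{\C}$. The action on $Q$ identifies $\Sp_4(\C)$ with $\mathrm{Spin}_5(\C)$, and $V_l$ is the space of homogeneous harmonic polynomials of degree $l$ on $Q$. A plane $U$ determines the vector $x_U \in Q$ that acts by $1$ on $U$ and by $-1$ on $U^{\perp}$. Its stabilizer is $\SL(U) \times \SL(U^{\perp}) = \mathrm{Spin}_4(\C)$. By the classical branching rule, the $V_l$ are the only irreducible representations with a nonzero vector fixed by this subgroup, and
\begin{equation}
\label{eqn:branching}
V_l \cong \bigoplus_{j=0}^{l} \mathrm{Sym}^j\, U \otimes \mathrm{Sym}^j\, U^{\perp}.
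\end{equation}
Let $\epsilon_U : V_l \to \C$ be evaluation at $x_U$. This functional is nonzero, and
\begin{equation}
\label{eqn:epsilon}
\epsilon_{gU}(gv) = \epsilon_U(v) \quad (g \in \Sp_4(\C)) \qquad \text{and} \qquad \epsilon_{U^{\perp}} = (-1)^l \epsilon_U.
\end{equation}
Let $z_U \in V_l$ be the unique $\SL(U) \times \SL(U^{\perp})$-invariant vector with $\epsilon_U(z_U)=1$.

For a primitive $a \in H$, let $\Heis(a) < \Sp_4(\C)$ be the Heisenberg group of elements that fix $a$ and act trivially on $a^{\perp}/a$. It acts transitively on the planes containing $a$, and its intersection with $\Sp_4(\Z,L)$ is Zariski dense in it.

\subsection{The mapping class group}
\label{section:mcg}

A reference for the following facts is \cite{FarbMargalit}. Every primitive $a \in H$ is the class of an oriented nonseparating simple closed curve, and $\Torelli_2$ acts transitively on these curves. Hence the stabilizer of such a curve surjects onto the stabilizer of $a$ in $\Sp_4(\Z)$. The group $\Torelli_2$ is generated by twists about separating curves \cite{Powell}.

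Let $\alpha_1,\ldots,\alpha_5$ be the standard chain of curves on $\Sigma_2$ and set $t_i = T_{\alpha_i}$. There is a surjection $\pi : B_6 \to \Mod_2$ taking the standard generator $\sigma_i$ to $t_i$. It takes the half twist $\sigma_{\alpha}$ about an arc $\alpha$ to the Dehn twist about the preimage of $\alpha$ under the hyperelliptic double cover. We call the homology class $\pm a$ of this preimage the {\em class} of the arc.

The action on the Weierstrass points identifies $\Sp_4(\Z/2)$ with $S_6$ and $\PP(2)$ with the set of $2$-element subsets of $\{1,\ldots,6\}$. Two subsets are adjacent when they are disjoint. The group $\Mod_2' = \pi(B_5)$ is the stabilizer of the sixth Weierstrass point, so it contains $\Mod_2(2)$. The kernel of $\pi|_{B_5}$ is generated by the central element $\zeta = (\sigma_1\sigma_2\sigma_3\sigma_4)^{10}$.

The unreduced Burau representation of $B_5$ at $t=-1$ is $H \oplus \Z$ (see \cite[\S 2]{BrendleMargalit}), so $B_5[m] = B_5 \cap \pi^{-1}(\Mod_2(m))$. The exponent sum $e : B_5 \to \Z$ satisfies $e(\zeta) = 40 \neq 0$. Therefore
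\begin{equation}
\label{eqn:b5split}
\HH^1(B_5[m]) = \C e \oplus \pi^{\ast} \HH^1(\Mod_2' \cap \Mod_2(m)).
\end{equation}

\section{The spectrum of $\Av_L$}
\label{section:spectrum}

\subsection{Prime powers}

Let $b,b',e_1,e_2$ be a symplectic basis for $H$ with $\omega(b,b')=1$. The vectors in $H/L$ that span a line adjacent to $[b]$ are
\begin{equation}
\label{eqn:neighbors}
rb + r_1 e_1 + r_2 e_2 \qquad (r \in \Z/L \text{ and } (r_1,r_2) \in (\Z/L)^2 \text{ unimodular}).
\end{equation}
They form a single orbit under the stabilizer of $b$ in $\Sp_4(\Z)$. It also follows from \eqref{eqn:neighbors} that for $L' \mid L$, the operator $\Av_L$ restricts to $\Av_{L'}$ on the subspace $\Fun(\PP(L'))$. By the Chinese remainder theorem, $\Av_L$ is the tensor product of the operators $\Av_{p^k}$, where $p^k$ runs over the prime powers exactly dividing $L$.

For $q=p^k$, each line has $q^2(p+1)/p$ neighbors. Let $S$ be the adjacency operator, so that $S = (q^2(p+1)/p)\,\Av_q$. It is self-adjoint and has trace $0$. We will compare it with the operator
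$$(Rf)([a]) = \sum_{[b]\,:\,\omega(a,b)=0} f([b]).$$

\begin{lemma}
\label{lemma:prime}
For $p$ prime, the eigenvalues of $\Av_p$ are $1$ and $\frac{p-1}{p(p+1)}$ and $-\frac{1}{p}$. Their multiplicities are $1$ and $\frac{p(p+1)^2}{2}$ and $\frac{p(p^2+1)}{2}$. The three eigenspaces are irreducible $\Sp_4(\Z/p)$-modules.
\end{lemma}
\begin{proof}
This is the well-known spectrum of the symplectic generalized quadrangle. We have $R = S+1$. In projective $3$-space a hyperplane has $p^2+p+1$ points, and two distinct hyperplanes share $p+1$ points. Thus $R^2 = p^2$ on functions with sum zero, and on these functions $S$ has eigenvalues $\pm p-1$. The multiplicities are determined by the trace. By Witt's theorem, $\Sp_4(\Z/p)$ has three orbits on $\PP(p) \times \PP(p)$, which gives irreducibility.
\end{proof}

\begin{lemma}
\label{lemma:primepower}
Let $q=p^k$ with $k \geq 2$, and let $\mathcal{N}$ be the orthogonal complement of $\Fun(\PP(q/p))$ in $\Fun(\PP(q))$. The eigenvalues of $\Av_q$ on $\mathcal{N}$ are $0$ and $\pm \frac{1}{p^{k-1}(p+1)}$. Each nonzero eigenvalue has multiplicity $\frac{1}{2}(p^3-p)\,|\PP(q/p)|$.
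\end{lemma}
\begin{proof}
The space $\mathcal{N}$ consists of the functions that sum to zero on each fiber of $\PP(q) \to \PP(q/p)$. It is preserved by $S$. We first show that
\begin{equation}
\label{eqn:radon}
\|Rf\| = q\,\|f\| \qquad (f \in \mathcal{N}).
\end{equation}
Define $\tilde{f} : H/q \to \C$ by $\tilde{f}(v) = f([v])$ if $v \not\equiv 0 \pmod p$, and $\tilde{f}(v)=0$ otherwise. Summing first over the generators of each line, we get
$$\sum_{v \in H/q} \tilde{f}(v)\, e^{2\pi i\, \omega(a,v)/q} \;=\; q \sum_{[b]\,:\,\omega(a,b)=0} f([b]) \;-\; \frac{q}{p} \sum_{[b]\,:\,p\,\omega(a,b)=0} f([b]).$$
The second sum on the right runs over a union of fibers, so it vanishes. So does the first if $a \equiv 0 \pmod p$. The Fourier transform of $\tilde{f}$ is therefore $q\,\widetilde{Rf}$. Since $H/q$ has order $q^4$, Plancherel's formula gives \eqref{eqn:radon}.

The fiber through $[b]$ consists of the lines $[b + (q/p)x]$ with $x \in (H/p)/\langle b \rangle$. For a nonzero $y \in H/p$ with $\omega(y,b) \equiv 0 \pmod p$, let $f_{b,y}$ be the function supported on this fiber with values $e^{2\pi i\, \omega(y,x)/p}$. Choosing one $b$ for each fiber, we obtain an orthogonal basis for $\mathcal{N}$.

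The sum defining $(Rf_{b,y})([a])$ either is empty or runs over an affine hyperplane of $(H/p)/\langle b \rangle$ with direction $a^{\perp}/\langle b \rangle$. It therefore vanishes unless $a$ is proportional to $y$ modulo $p$. Now, $Sf_{b,y}$ is obtained from $Rf_{b,y}$ by replacing its values with $0$ at those $[a]$ for which $a$ is proportional to $b$ modulo $p$. Hence $Sf_{b,y} = 0$ if $y \in \langle b \rangle$, and $Sf_{b,y} = Rf_{b,y}$ otherwise.

Thus $S = R\,\Pi$ on $\mathcal{N}$, where $\Pi$ is an orthogonal projection of rank $(p^3-p)\,|\PP(q/p)|$. Since $S$ is self-adjoint, \eqref{eqn:radon} gives $S^2 = q^2\,\Pi$ on $\mathcal{N}$. Finally, $\Av_q$ and $\Av_{q/p}$ both have trace $0$, so the eigenvalues $q$ and $-q$ of $S|_{\mathcal{N}}$ have the same multiplicity.
\end{proof}

\subsection{The large eigenvalues}
\label{section:largeeigenvalues}

Lemmas \ref{lemma:prime} and \ref{lemma:primepower} provide the following modules.
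\begin{itemize}
\item $W_9$ and $W_5$ are the eigenspaces of $\Av_2$ for $\frac16$ and $-\frac12$.
\item $W_{24}$ and $W_{15}$ are the eigenspaces of $\Av_3$ for $\frac16$ and $-\frac13$.
\item $W_{45}$ is the eigenspace of $\Av_4|_{\mathcal{N}}$ for $\frac16$.
\item $W_{75} = W_5 \otimes W_{15} \subset \Fun(\PP(6))$.
\end{itemize}
Set $W = W_9 \oplus W_{24} \oplus W_{45} \oplus W_{75} \subset \Fun(\PP(12))$ and $\lambda_l = (-1)^l (l+1)(l+2)/12$.

\begin{proposition}
\label{proposition:eigenspaces}
The $\lambda_l$-eigenspace of $\Av_L$ is as described in the three items of Theorem \ref{theorem:twisted}.
\end{proposition}
\begin{proof}
We have $\lambda_0 = \frac16$ and $\lambda_1 = -\frac12$ and $\lambda_2 = 1$, while $|\lambda_l| > 1$ for $l \geq 3$. An eigenvalue of $\Av_L$ is a product of local eigenvalues, one for each prime dividing $L$. Apart from the eigenvalue $1$ on the constants, the local eigenvalues of absolute value at least $\frac16$ are
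$$-\tfrac12,\ \tfrac16 \ \text{ (level $2$)}, \qquad \pm\tfrac16 \ \text{ (level $4$)}, \qquad -\tfrac13,\ \tfrac16 \ \text{ (level $3$)}, \qquad -\tfrac15 \ \text{ (level $5$)}.$$
The only product of two or more of these, taken at distinct primes, that has absolute value at least $\frac16$ is $(-\frac12)(-\frac13)$. The proposition follows.
\end{proof}

\section{Evaluating cocycles on Dehn twists}
\label{section:twists}

Throughout this section, fix $L \geq 1$ and set $\Gamma = \Mod_2(L)$.

\subsection{The function associated to a cohomology class}

\begin{lemma}
\label{lemma:separating}
Let $V$ be an irreducible algebraic representation of $\Sp_4(\C)$ and let $c : \Gamma \to V$ be a cocycle.
\begin{enumerate}
\item If $c(T_s)=0$ for all separating curves $s$, then $c$ is a coboundary.
\item If the separating curve $s$ induces the splitting $H_{\C} = U \oplus U^{\perp}$, then $c(T_s)$ is fixed by $\SL(U) \times \SL(U^{\perp})$.
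\end{enumerate}
In particular, $\HH^1(\Gamma;V)=0$ unless $V$ is one of the $V_l$.
\end{lemma}
\begin{proof}
By Theorem \ref{theorem:raghunathan} and the $5$-term exact sequence of
$$1 \longrightarrow \Torelli_2 \longrightarrow \Gamma \longrightarrow \Sp_4(\Z,L) \longrightarrow 1,$$
the restriction map $\HH^1(\Gamma;V) \to \mathrm{Hom}(\Torelli_2,V)$ is injective. This gives the first claim. By \eqref{eqn:commute}, the vector $c(T_s)$ is fixed by the centralizer of $T_s$ in $\Gamma$. The image of this centralizer contains a Zariski dense subgroup of $\SL(U) \times \SL(U^{\perp})$, which gives the second claim.
\end{proof}

Now let $x \in \HH^1(\Gamma;V_l)$ be represented by $c$. For a nonseparating curve $\alpha$ with class $a$ and a plane $U$ containing $a$, define
$$\phi_x(a) = \frac{1}{L}\,\epsilon_U\big(c(T_{\alpha}^L)\big).$$

\begin{lemma}
\label{lemma:welldefined}
The number $\phi_x(a)$ depends only on $x$ and on the reduction of $a$ modulo $L$. It is unchanged when $x$ is restricted to a deeper level. For $g \in \Mod_2$, we have $\phi_{g \cdot x}(ga) = \phi_x(a)$.
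\end{lemma}
\begin{proof}
The twist $T_{\alpha}$ acts through $\SL(U)$, so $\epsilon_U$ vanishes on $(T_{\alpha}-1)V_l$. This gives independence of the cocycle and of the level. If $g \in \Gamma$ fixes $\alpha$, then by \eqref{eqn:commute} the vector $(g-1)\,c(T_{\alpha}^L)$ lies in $(T_{\alpha}-1)V_l$. Hence $U$ and $g^{-1}U$ give the same value. The images of these $g$ include a Zariski dense subgroup of $\Heis(a)$, so all planes containing $a$ give the same value.

By \eqref{eqn:epsilon}, the pairs $(x,\alpha)$ and $(g \cdot x, g\alpha)$ give the same value for every $g \in \Mod_2$. Since $\Gamma$ fixes $x$, the value depends only on the $\Gamma$-orbit of $\alpha$. This orbit is determined by $a$ modulo $L$, because $\Torelli_2 < \Gamma$.
\end{proof}

We will use the following averaging construction. Let $J$ be a subgroup of $\Mod_2$, and let $\overline{x}$ be the average of the classes $g \cdot x$ over $g \in J/(J \cap \Gamma)$. The restriction of $\overline{x}$ to $J \cap \Gamma$ is $J$-invariant, so it is the restriction of the class of a cocycle $c_J : J \to V_l$. If $T_{\alpha} \in J$ and $a \in U$, then
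\begin{equation}
\label{eqn:average}
\epsilon_U(c_J(T_{\alpha})) = \frac{1}{L}\,\epsilon_U(c_J(T_{\alpha}^L)) = \phi_{\overline{x}}(a) = \text{the average of $\phi_x$ over the $J$-orbit of $a$ in $H/L$}.
\end{equation}

\begin{lemma}
\label{lemma:injective}
Suppose that every essential separating curve bounds a one-holed torus such that $\phi_x$ vanishes on the classes of all nonseparating curves in that torus. Then $x=0$. In particular, the map $x \mapsto \phi_x$ is injective.
\end{lemma}
\begin{proof}
Let $s$ bound such a torus, with homology $U$. Let $J$ be generated by the twists about two curves in the torus that meet once. Then $J$ acts through $\SL(U)$ and contains $T_s$ in its center. The map $\epsilon_U \circ c_J$ is a homomorphism, and by \eqref{eqn:average} it vanishes on the generators of $J$. For $g \in J$ we have $\epsilon_U((g \cdot c)(T_s)) = \epsilon_U(c(T_s))$, so $\epsilon_U(c(T_s)) = \epsilon_U(c_J(T_s)) = 0$. By Lemma \ref{lemma:separating}, the vector $c(T_s)$ is a multiple of $z_U$. Thus $c(T_s)=0$ for all $s$, and $x=0$.
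\end{proof}

\subsection{Cocycles on the stabilizer of a curve}

For the rest of this section, $J$ is the stabilizer of the oriented curve $\alpha_1$ and $b$ is the class of $\alpha_1$. The group $J$ contains $t_1,t_3,t_4,t_5$ and centralizes $t_1$. Let $s$ be the boundary of a regular neighborhood of $\alpha_4 \cup \alpha_5$, and let $U$ be spanned by the classes of $\alpha_1$ and $\alpha_2$. Thus $U^{\perp}$ is spanned by the classes of $\alpha_4$ and $\alpha_5$.

\begin{lemma}
\label{lemma:relation}
There exist $g_1,g_2 \in J$ that act on $H$ through $\Heis(b)$ and satisfy $t_1^2 = [g_1,g_2]\,T_s$.
\end{lemma}
\begin{proof}
Set $\Delta = t_5 (t_4 t_5)(t_3 t_4 t_5)$ and $D = (t_5t_4t_5)^2$. The chain relations say that $\Delta^2 = t_1^2$ and $D^2 = T_s$. We use three standard identities in the four-strand braid group. Conjugation by $\Delta$ exchanges $t_3$ and $t_5$, the element $D$ commutes with $t_5$, and
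$$\Delta^2 = (t_3 t_4 t_5^2 t_4 t_3)\,D = t_3\, D\, t_3\, t_5^{-2}\, D.$$
Set $g_1 = t_3t_5^{-1}$ and $g_2 = D\Delta^{-1}$. Then $g_2g_1^{-1}g_2^{-1} = Dg_1D^{-1}$, so
$$[g_1,g_2] = t_3\,D\,t_3\,t_5^{-2}\,D^{-1} = \Delta^2D^{-2} = t_1^2\,T_s^{-1}.$$
The twists $t_3$ and $t_5$ act in the same way on $b^{\perp}/b$, and replacing $t_3$ by $t_5$ turns $\Delta$ into $D$. Hence $g_1$ and $g_2$ act trivially on $b^{\perp}/b$.
\end{proof}

\begin{proposition}
\label{proposition:identity}
Every cocycle $c : J \to V_l$ satisfies
$$(l+1)(l+2)\,\epsilon_U(c(t_1)) = 12\,\epsilon_U(c(t_5)).$$
\end{proposition}

\begin{remark}
For $l=0$, this is immediate from the relation $(t_3t_4t_5)^4 = t_1^2$. That case suffices for Theorems \ref{theorem:betti} and \ref{theorem:braid}.
\end{remark}

\begin{proof}[Proof of Proposition \ref{proposition:identity}]
Write $\epsilon = \epsilon_U$ and $z = z_U$, and set $\mu = \epsilon(c(t_1))$. The map $\epsilon \circ c$ is a homomorphism on $\langle t_4,t_5 \rangle$. In this group $t_4$ and $t_5$ are conjugate and $T_s = (t_4t_5)^6$, so $\epsilon(c(T_s)) = 12\,\epsilon(c(t_5))$. We must therefore show that
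\begin{equation}
\label{eqn:goal}
\epsilon(c(T_s)) = (l+1)(l+2)\,\mu.
\end{equation}

The twist $t_1$ acts as $\exp N$ for a nilpotent $N \in \SlLie(U)$. Complete $N$ to an $\SlLie_2$-triple $(N,h,N^-)$ in $\SlLie(U)$, so that $[h,N]=2N$ and $[N,N^-]=h$. We call the eigenvalues of $h$ {\em weights}. The vector $z$ has weight $0$, the functional $\epsilon$ vanishes on vectors of nonzero weight, and $N$ is injective on each weight space of negative weight. The Lie algebra of $\Heis(b)$ is the sum of the weight $1$ and weight $2$ parts of $\SpLie_4$, and the weight $2$ part is $\C N$. Let $X$ and $Y$ be the weight $1$ components of the logarithms of the actions of $g_1$ and $g_2$. By Lemma \ref{lemma:relation},
$$[X,Y] = 2N.$$
Set $X^- = [N^-,X]$ and $Y^- = [N^-,Y]$. These have weight $-1$ and satisfy $[N,X^-]=X$ and $[N,Y^-]=Y$.

By \eqref{eqn:commute}, the image of $c(t_1)$ in $V_l/(t_1-1)V_l$ is fixed by $t_4$ and $t_5$, hence by $\SL(U^{\perp})$. By \eqref{eqn:branching}, it is a multiple of the image of $z$. Subtracting a coboundary changes neither side of \eqref{eqn:goal}, so we can assume that $c(t_1) = \mu z$. Then \eqref{eqn:commute} gives
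$$(\exp N - 1)\,c(g_1) = \mu\,(g_1-1)z = \mu Xz + (\text{terms of weight at least $2$}).$$
Considering the component of $c(g_1)$ of lowest weight, we see that $c(g_1)$ has no components of weight less than $-1$. Its component of weight $-1$ is taken by $N$ to $\mu Xz = \mu NX^-z$, so it equals $\mu X^-z$. Similarly, $c(g_2)$ is the sum of $\mu Y^-z$ and terms of nonnegative weight. The cocycle identity gives
$$c([g_1,g_2]) = (1-g_1g_2g_1^{-1})\,c(g_1) + (g_1 - [g_1,g_2])\,c(g_2),$$
and the weight $0$ component of this is $\mu\,(XY^- - YX^-)z$.

We evaluate this vector using the Casimir element $\Omega$ of the form $(A,B) = \mathrm{Tr}_{H_{\C}}(AB)$ on $\SpLie_4$. In the standard coordinates on weights, the dual form is half the Euclidean one and the half sum of the positive roots is $(2,1)$. Thus $\Omega$ acts on $V_l$ by
$$\tfrac12\big(l(l+4) + l(l+2)\big) = l(l+3).$$
The subalgebra $\mathfrak{k} = \SlLie(U) \oplus \SlLie(U^{\perp})$ kills $z$. Its orthogonal complement has basis $X,Y,X^-,Y^-$, and the bracket of any two of these lies in $\mathfrak{k}$. Since $(N,N^-)=1$, invariance of the form shows that the only nonzero pairings among them are $(X,Y^-)=-2$ and $(Y,X^-)=2$. Hence
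$$l(l+3)\,z = \Omega z = \tfrac12\big(-XY^- - Y^-X + YX^- + X^-Y\big)z = -(XY^- - YX^-)z.$$
We conclude that $\epsilon(c([g_1,g_2])) = -l(l+3)\mu$.

Finally, $[g_1,g_2]$ acts as $\exp(2N)$, which preserves $\epsilon$. Applying $\epsilon \circ c$ to the relation of Lemma \ref{lemma:relation} therefore gives $2\mu = -l(l+3)\mu + \epsilon(c(T_s))$. This is \eqref{eqn:goal}.
\end{proof}

\subsection{The eigenvalue equation}

\begin{proposition}
\label{proposition:embedding}
For $x \in \HH^1(\Gamma;V_l)$, the function $\phi_x$ descends to $\PP(L)$ and satisfies $\Av_L\phi_x = \lambda_l\phi_x$. Thus $x \mapsto \phi_x$ is an equivariant injection $\HH^1(\Gamma;V_l) \hookrightarrow \ker(\Av_L - \lambda_l)$.
\end{proposition}
\begin{proof}
Apply Proposition \ref{proposition:identity} to $c_J$. By \eqref{eqn:average}, we have $\epsilon_U(c_J(t_1)) = \phi_x(b)$. The $J$-orbit in $H/L$ of the class of $\alpha_5$ is the set \eqref{eqn:neighbors}. Hence $\epsilon_{U^{\perp}}(c_J(t_5))$ is the average of $\phi_x$ over all vectors that span a line adjacent to $[b]$. By \eqref{eqn:epsilon}, this average equals $\lambda_l\phi_x(b)$.

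Replacing $x$ by its translates, we obtain the same identity for every primitive vector $b$. The average depends only on the line $[b]$, and $\lambda_l \neq 0$, so $\phi_x(b)$ depends only on $[b]$. The identity then says that $\Av_L\phi_x = \lambda_l\phi_x$. Equivariance and injectivity were proven in Lemmas \ref{lemma:welldefined} and \ref{lemma:injective}.
\end{proof}

\section{The moduli space of genus two curves}
\label{section:proofs}

\subsection{Constructing cohomology classes}

We now show that all the modules allowed by Proposition \ref{proposition:embedding} occur. We identify a class $x$ with the function $\phi_x$. We will need the following two known results.

\begin{theorem}[{Watanabe, \cite[\S 6]{Watanabe}}]
\label{theorem:watanabe}
We have $\HH^1(\Mod_2;V_2) \neq 0$.
\end{theorem}

\begin{theorem}[{Coxeter \cite{Coxeter}, Orlik-Solomon \cite{OrlikSolomon}; see also \cite{BroueMalleRouquier}}]
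\label{theorem:g32}
Let $P$ be the normal closure of $\sigma_1^3$ in $B_5$. Then $B_5/P$ is the complex reflection group $G_{32}$, which has order $3\,|\Sp_4(\Z/3)|$. The group $P$ is the fundamental group of the complement in $\C^4$ of the $40$ reflecting hyperplanes of $G_{32}$.
\end{theorem}

\begin{lemma}
\label{lemma:level4}
We have $\HH^1(\Mod_2(4)) = W_9 \oplus W_{45}$.
\end{lemma}
\begin{proof}
The left side is contained in the right side by Propositions \ref{proposition:eigenspaces} and \ref{proposition:embedding}. It has dimension $54$ by \eqref{eqn:km} and \eqref{eqn:b5split}.
\end{proof}

\begin{lemma}
\label{lemma:level6}
We have $\HH^1(\Mod_2(6)) = W_9 \oplus W_{24} \oplus W_{75}$.
\end{lemma}
\begin{proof}
The group $B_5$ surjects onto $\Sp_4(\Z/3)$, so $P$ has index $3$ in $B_5[3]$ (compare \cite{BDOS}). The central element $\zeta \in B_5[3]$ does not lie in $P$, since $3 \nmid e(\zeta)$. Hence $B_5[3] = P\langle \zeta \rangle$ acts trivially on $\HH^1(P)$, and $b_1(B_5[3]) = b_1(P) = 40$. By \eqref{eqn:b5split}, the subspace of $\HH^1(\Mod_2(6))$ fixed by $S_5 \times 1 < S_6 \times \Sp_4(\Z/3)$ has dimension $39$.

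The group $S_5$ has two orbits on $\PP(2)$. Its invariants in $W_5 \oplus W_9$ are therefore spanned by the function that equals $2$ on pairs containing $6$ and $-1$ on the other pairs. Averaging over disjoint pairs multiplies this function by $-\frac12$, so it lies in $W_5$. The $S_5$-invariants in $W_9$, $W_{24}$ and $W_{75}$ thus have dimensions $0$, $24$ and $15$. These three modules are irreducible and pairwise nonisomorphic, and $\HH^1(\Mod_2(6))$ is a submodule of their sum. It must therefore contain $W_{24}$ and $W_{75}$. It contains $W_9 = \HH^1(\Mod_2(2))$ by Lemma \ref{lemma:level4}.
\end{proof}

\begin{lemma}
\label{lemma:burau}
We have $\HH^1(\Mod_2(2);V_1) = W_5$.
\end{lemma}
\begin{proof}
Since $W_5$ is irreducible, it is enough to find one nonzero class. Let $\rho_t$ be the reduced Burau representation of $B_5$, so $\rho_{-1}$ is the action on $H_{\C}$. Let $c(g)$ be the traceless part of $(\frac{d}{dt}\rho_t(g))\,\rho_t(g)^{-1}$ at $t=-1$. Then $c$ is a cocycle with values in $\SlLie(H_{\C}) \cong \SpLie_4 \oplus V_1$. Since $\rho_t(\zeta)$ is a scalar, $c$ descends to $\Mod_2'$.

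The braid $(\sigma_1\sigma_2)^6$ maps into $\Torelli_2$, and its image under $\rho_t$ has eigenvalues $t^6,t^6,1,1$. The derivative at $t=-1$ thus has eigenvalues $-6,-6,0,0$, and is not a scalar. Hence $c$ is nonzero on $\Torelli_2$, and its class in $\HH^1(\Mod_2(2);\SpLie_4 \oplus V_1)$ is nonzero. By Lemma \ref{lemma:separating}, the summand $\SpLie_4$ contributes nothing.
\end{proof}

\subsection{The proofs of Theorems \ref{theorem:betti} and \ref{theorem:twisted} and their corollaries}

\begin{proof}[Proof of Theorem \ref{theorem:twisted}]
By Lemma \ref{lemma:separating} and Propositions \ref{proposition:eigenspaces} and \ref{proposition:embedding}, it remains to realize each $\phi \in \ker(\Av_L-\lambda_l)$. Theorem \ref{theorem:watanabe} and Lemmas \ref{lemma:level4}--\ref{lemma:burau} give a class $x \in \HH^1(\Mod_2(12L);V_l)$ with $\phi_x=\phi$. Since $\phi$ is invariant under $\Mod_2(L)$, so is $x$. Hence $x$ comes from $\HH^1(\Mod_2(L);V_l)$.
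\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:betti}]
The table is the case $l=0$ of Theorem \ref{theorem:twisted}. By Theorem \ref{theorem:csp}, the group $\Gamma$ contains some $\Mod_2(L)$, and restriction to a finite-index subgroup is injective on cohomology.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:completion}]
The continuous cohomology $\HH^1(\mathfrak{u}_{\Gamma})$ is the sum of $\HH^1(\Gamma;V) \otimes V^{\ast}$ over the irreducible representations $V$ (see \cite{HainInfinitesimal} and \cite[\S 5]{Watanabe}). By Theorems \ref{theorem:twisted} and \ref{theorem:csp}, its dimension is at most $153 + 5 \cdot 5 + 14 = 192$, with equality for $\Mod_2(12)$. This dimension is the minimal number of topological generators of the pronilpotent Lie algebra $\mathfrak{u}_{\Gamma}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:units}]
Let $\overline{X}$ be a smooth projective compactification of $X = \Moduli_2(L)$ whose boundary is a normal crossings divisor with components $D_i$. It is birational to the smooth Siegel threefold of level $L$, whose first Betti number is zero by Theorem \ref{theorem:raghunathan}. Thus $\HH^1(\overline{X};\Q)=0$, so $\mathrm{Pic}(\overline{X}) \otimes \Q$ injects into $\HH^2(\overline{X};\Q)$. The Gysin sequence gives
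$$\HH^1(X;\Q) \cong \ker\Big(\bigoplus_i \Q D_i \to \HH^2(\overline{X};\Q)\Big) = \ker\Big(\bigoplus_i \Z D_i \to \mathrm{Pic}(\overline{X})\Big) \otimes \Q,$$
and the last kernel is $\mathcal{O}(X)^{\times}/\C^{\times}$. This proves the first claim. The second follows because the groups for levels $12$ and $12L$ have the same rank.
\end{proof}

\section{The level $m$ braid groups}
\label{section:braid}

Let $E_n$ be the direct limit of the spaces $\HH^1(B_n[m])$ under restriction. The group $B_n$ acts on $E_n$, and the invariants of $B_n[m]$ are $\HH^1(B_n[m])$. For $f \in \HH^1(B_n[m])$ and an arc $\alpha$, set $\phi_f(\alpha) = f(\sigma_{\alpha}^m)/m$. This depends only on the image of $f$ in $E_n$.

\subsection{Five strands}

By \eqref{eqn:b5split} and Theorem \ref{theorem:twisted}, we have $E_5 = \C e \oplus \pi^{\ast}W$. The image of $B_5$ in $\Sp_4(\Z/12)$ is $G' \times \Sp_4(\Z/3)$, where $G' < \Sp_4(\Z/4)$ is the preimage of $S_5$.

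\begin{proof}[Proof of Theorem \ref{theorem:braid} for $B_5$]
If $m$ is even, then $\Mod_2(m) < \Mod_2'$, so $b_1(B_5[m]) = 1 + b_1(\Mod_2(m))$. If $m$ is odd, then the image of $B_5[m]$ in $\Sp_4(\Z/12)$ equals that of $B_5[3]$ when $3 \mid m$, and equals that of $B_5$ otherwise. Hence $b_1(B_5[m])$ is $40$ or $1$, respectively.
\end{proof}

To pass to six strands, we need to know which classes in $E_5$ are supported on a single line. The classes of the arcs of $B_5$ are the primitive vectors that reduce modulo $2$ to one of the ten pairs not containing $6$. Let $\PP' \subset \PP(4)$ be the set of $80$ lines lying over these pairs. The group $G'$ acts transitively on $\PP'$. For $f = re + \pi^{\ast}x$ we have $\phi_f = r + \phi_x$, which we regard as a function on $\PP' \times \PP(3)$.

\begin{lemma}
\label{lemma:support}
The map $f \mapsto \phi_f$ is injective on $E_5$. Suppose that $f \in E_5$ is nonzero, that $d \geq 2$, and that $\phi_f$ is supported on the arcs whose class spans a fixed line $\ell \in \PP(d)$. Then one of the following holds.
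\begin{itemize}
\item $d=2$ and $f \in \HH^1(B_5[4])$.
\item $d=3$ and $\phi_f$ is constant on the set of arcs whose class spans $\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $b_1(B_5)=1$, the module $W$ has no $B_5$-invariants. The average of $\phi_f$ over $\PP' \times \PP(3)$ is therefore $r$. If $\phi_f=0$, then $r=0$ and $\phi_x$ vanishes on $\PP' \times \PP(3)$. Every essential separating curve bounds a one-holed torus that misses the sixth Weierstrass point, so $x=0$ by Lemma \ref{lemma:injective}. Thus $E_5$ is identified with a subspace
$$(R_{55} \otimes \C) \oplus (\C \otimes W_{24}) \oplus (R_5 \otimes W_{15}) \subset \Fun(\PP') \otimes \Fun(\PP(3)).$$
Here $\C$ denotes the constants, $R_{55}$ and $R_5$ are $G'$-modules of dimensions $55$ and $5$, and the first summand is $\HH^1(B_5[4])$.

Now let $f$ be as in the lemma. Choose $a$ in the support of $\phi_f$ and $a' \in H$ with $\omega(a,a')=1$. Then $a+12a'$ is also in the support, so $d$ divides $\omega(a,a+12a')=12$.

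Suppose that $d$ is even, and set $d' = \gcd(d,4)$. The three components of $\phi_f$ are obtained by projecting in the second tensor factor, so each is supported over a single point of $\PP(d')$. The $G'$-translates of a nonzero function on $\PP'$ with this property span a space of dimension at least $10$ if $d'=2$, and of dimension $80$ if $d'=4$. Hence $d'=2$ and only the first component is nonzero. Then $\phi_f$ is constant in the $\PP(3)$-direction, so $d=2$.

The remaining case is $d=3$. Here $\phi_f = \psi \otimes \mathbf{1}_{\ell}$ for some $\psi \in \Fun(\PP')$. The indicator function $\mathbf{1}_{\ell}$ generates the module $\Fun(\PP(3))$, so it has a nonzero component in $W_{24}$. Thus $\psi$ is constant.
\end{proof}

\subsection{Six strands}
\label{section:six}

The groups $B_6[m]$ have the following description (see \cite[\S 2]{BrendleMargalit}). Let $\widetilde{H} = \HH_1(\Sigma_3;\Z)$, with basis $v_1,\ldots,v_6$ coming from a chain of curves oriented so that $\omega(v_i,v_{i+1})=1$. The generator $\sigma_i$ acts by the transvection along $v_i$, and $B_6[m]$ is the kernel of the action on $\widetilde{H}/m$. The vector $\delta = v_1+v_3+v_5$ is fixed, and $\delta^{\perp}/\delta = H$. The generator of the center $Z$ of $B_6$ acts by the square of the transvection along $\delta$. Also, $B_6[2]$ is the pure braid group.

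Set $K = \pi^{-1}(\Torelli_2)$. Since $K < B_6[2]$, an element $k \in K$ acts on $\delta^{\perp}$ by
$$v \mapsto v + 2\,\omega(v,\kappa(k))\,\delta$$
for a unique $\kappa(k) \in H$. The map $\kappa : K \to H$ is a $B_6$-equivariant homomorphism. An element of its kernel acts on $\widetilde{H}$ by an even power of the transvection along $\delta$. Hence $\ker \kappa = Z \cdot \BI_6$, and this group acts trivially on $E_6$.

\begin{lemma}
\label{lemma:slide}
The map $\kappa$ is surjective. If $\alpha$ is an arc with class $a$, then the image under $\kappa$ of the centralizer of $\sigma_{\alpha}$ in $K$ contains $a^{\perp}$.
\end{lemma}
\begin{proof}
Let $\beta$ be an arc whose preimage has class $v \in \delta^{\perp}$. Form an arc $\beta'$ by joining $\beta$ with a band to a circle parallel to the boundary of the disc. The two arcs are isotopic on the sphere, so $\sigma_{\beta'}\sigma_{\beta}^{-1} \in \ker \pi$. The preimage of $\beta'$ has class $v \pm 2\delta$, so $\kappa(\sigma_{\beta'}\sigma_{\beta}^{-1})$ is the image of $\pm v$ in $H$. This proves surjectivity.

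For the second claim, we can assume that $\sigma_{\alpha} = \sigma_1$. For the arcs of $\sigma_3$, $\sigma_4$ and $\sigma_5$, the construction can be performed in the complement of $\alpha$. The images of $v_3,v_4,v_5$ in $H$ span $a^{\perp}$.
\end{proof}

\begin{lemma}
\label{lemma:detect}
A class $f \in E_6$ that restricts to zero on every conjugate of $B_5$ is zero.
\end{lemma}
\begin{proof}
Brendle, Margalit and Putman \cite[Theorem C]{BrendleMargalitPutman} proved that $\BI_6$ is generated by squares of twists about curves surrounding $3$ or $5$ marked points. Each of these lies in a conjugate of $B_5$. Thus $f$ factors through the image $G$ of some $B_6[m]$ in $\Sp(\widetilde{H})$. The group $G$ is an extension of a finite-index subgroup of $\Sp_4(\Z)$ by a subgroup $G_0$ of the integral Heisenberg group of $\delta$. By Lemma \ref{lemma:slide}, the image of $G_0$ in $H$ has finite index, so $\HH_1(G_0;\Q) \cong H \otimes \Q$. This module has no coinvariants, and Theorem \ref{theorem:raghunathan} gives $\HH^1(G)=0$.
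\end{proof}

Through $\kappa$, the group $H$ acts on $E_6$, and every vector is fixed by a finite-index subgroup. Therefore $E_6 = \bigoplus_{\chi} E_6(\chi)$, where $\chi$ runs over the characters of $H$ of finite order and $E_6(\chi)$ is the $\chi$-eigenspace. The group $B_6$ permutes these summands.

\begin{proof}[Proof of Theorem \ref{theorem:braid} for $B_6$]
Let $\chi$ have order $d \geq 2$ and let $f \in E_6(\chi)$. If $\phi_f(\alpha) \neq 0$ for an arc $\alpha$ with class $a$, then Lemma \ref{lemma:slide} shows that $\chi$ is trivial on $a^{\perp}$. In that case $\ker \chi = a^{\perp} + dH$, so $a$ spans a line $\ell_{\chi} \in \PP(d)$ that is determined by $\chi$. Lemma \ref{lemma:support} therefore applies to the restriction of $f$ to each conjugate of $B_5$. By Lemma \ref{lemma:detect}, we have $E_6(\chi)=0$ for $d \geq 4$. The rest of the proof has five steps.

\begin{step}
If $\chi$ is trivial, then $E_6(\chi) \subset \HH^1(B_6[2]) + \pi^{\ast}W$.
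\end{step}

Set $K_0 = \ker \pi$. For $m$ even we have $\pi(B_6[m]) = \Mod_2(m)$, so a $K$-invariant class on $B_6[m]$ extends to $\pi^{-1}(\Mod_2(m)) = B_6[m]\,K_0$. There is an exact sequence
$$0 \longrightarrow \HH^1(\Mod_2(m)) \longrightarrow \HH^1\big(\pi^{-1}(\Mod_2(m))\big) \longrightarrow \HH^1(K_0)^{\Mod_2(m)}.$$
By the Birman exact sequence, the kernel of the map from $B_6/Z$ to the mapping class group of the six-punctured sphere is the fundamental group of that sphere. The map $\pi$ takes each peripheral loop to the hyperelliptic involution. Hence $K_0/Z$ is the fundamental group of the complement of the Weierstrass points in $\Sigma_2$.

It follows that $\HH^1(K_0)$ contains $\HH^1(\Sigma_2)$ as a submodule of codimension at most $5+1$. This submodule has no invariants, so the last term of the exact sequence has dimension at most $6$. For $m=2$, the first two terms have dimensions $9$ and $15$. Thus $\HH^1(B_6[2])$ surjects onto the last term for every even $m$, and the claim follows.

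\begin{step}
If $\chi$ has order $2$, then $E_6(\chi) \subset \HH^1(B_6[4])$.
\end{step}

Let $f \in E_6(\chi)$ and $g \in B_6[4]$. Since $\pi(B_5[4]) = \Mod_2(4)$, we can write $g=g'k$ with $g' \in B_5[4]$ and $k \in K \cap B_6[4]$. Then $\kappa(k) \in 2H$, so $k$ fixes $f$. By Lemma \ref{lemma:support}, the element $g'$ fixes the restriction of $f$ to $B_5$. Hence $g \cdot f - f$ vanishes on $B_5$. Conjugating both $f$ and $g$, we see that it vanishes on every conjugate of $B_5$. By Lemma \ref{lemma:detect}, it is zero.

\begin{step}
If $\chi$ has order $3$, then $\dim E_6(\chi) \leq 1$.
\end{step}

By Lemma \ref{lemma:support}, it is enough to show that a class $f \in E_6(\chi)$ that vanishes on $B_5$ is zero. The conjugates of $B_5$ are the braid groups of the subdiscs that omit one marked point. The stabilizer in $B_6$ of the sixth point is $K_0B_5$, so any two subdiscs that omit the same point differ by an element of $K$. Since $f$ is an eigenvector for $K$, it is enough to find for each $i \leq 5$ one subdisc omitting the point $i$ on which $f$ vanishes.

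Choose an arc $\alpha$ of $B_5$ whose class spans $\ell_{\chi}$ and which does not end at the point $i$. This is possible because $B_5$ acts transitively on $\PP' \times \PP(3)$. Choose a subdisc that omits the point $i$ and contains $\alpha$. Since $\phi_f(\alpha)=0$, Lemma \ref{lemma:support} shows that $f$ vanishes on this subdisc.

\begin{step}
If $\chi$ has order $3$, then $E_6(\chi) \cap \HH^1(B_6[3]) \neq 0$.
\end{step}

The $80$ characters of order $3$ are permuted transitively, so it is enough to treat one of them. The space of monic squarefree sextics $F$ has fundamental group $B_6$. Let $Y$ be its cover corresponding to $B_6[3]$. Let $C$ be the curve $y^2=F(x)$, with hyperelliptic involution $\iota$ and points $\infty_{\pm}$ at which $y/x^3 = \pm 1$. The local system $\HH_1(C,\{\infty_{\pm}\};\Z)$ is dual to $\delta^{\perp}$, so modulo $3$ it is trivial on $Y$. We can therefore choose over $Y$ a point $\eta$ of order $3$ in the Jacobian of $C$ and a class $\gamma$ modulo $3$ of paths from $\infty_-$ to $\infty_+$.

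By Riemann-Roch, $\eta$ is the class of $D - \infty_+ - \infty_-$ for a unique effective divisor $D$. A function with divisor $3(D - \infty_+ - \infty_-)$ lies in the span of $1,x,x^2,x^3,y$. It is not a polynomial in $x$, since $2\eta \neq 0$. We can thus normalize it to be $G(x)+y$. The coefficient $g_0$ of $x^3$ in $G$ is a regular function on $Y$. The function $r = (G+y)/(G-y)$ has divisor $3(D-\iota D)$, and
$$r(\infty_+) = r(\infty_-)^{-1} = \frac{g_0+1}{g_0-1} \neq 1.$$
Moving the points at infinity along a fixed curve shows that $g_0 \neq \pm 1$ on a dense open subset of $Y$. On this subset, define
$$u = r(\infty_+)\,\exp\Big(-\frac13 \int_{\gamma} \frac{dr}{r}\Big).$$
This is well-defined because the residues of $dr/r$ are divisible by $3$ and its periods lie in $2\pi i\Z$. We have $u^3 = r(\infty_+)$. Hence $u$ extends to a morphism $u : Y \to \C\PP^1 \setminus \mu_3$, where $\mu_3$ is the group of cube roots of unity.

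An element $k \in K$ acts on $Y$ fixing $\eta$ and changing $\gamma$ by $\pm 2\kappa(k)$. Since $D - \iota D$ has class $2\eta \neq 0$, the function $r$ is not a cube. Thus $K$ multiplies $u$ by a character of order $3$. In particular $u$ is not constant, so $u^{\ast} : \HH^1(\C\PP^1 \setminus \mu_3) \to \HH^1(Y) = \HH^1(B_6[3])$ is injective. The group $\mu_3$ acts on the source by its two nontrivial characters, and the claim follows.

\begin{step}
The Betti numbers of the groups $B_6[m]$ are as stated.
\end{step}

Let $W_{80}$ be the sum of the spaces $E_6(\chi)$ with $\chi$ of order $3$. By Steps 3 and 4, it has dimension $80$ and is fixed by $B_6[3]$. Steps 1 and 2 now give
$$E_6 = \HH^1(B_6[4]) \oplus \pi^{\ast}W_{24} \oplus W_{80} \oplus \pi^{\ast}W_{75}.$$
The four summands are fixed by $B_6[4]$, $B_6[3]$, $B_6[3]$ and $B_6[6]$, respectively. The sum is direct because the fourth powers of half twists have no common nonzero fixed vector in the last three summands, and these three have no irreducible constituents in common.

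The group $B_6[m]$ contains the $m$th powers of all half twists. The half twists generate $B_6$, and their squares generate $B_6[2]$. The invariants of $B_6[m]$ in the first summand are therefore $\HH^1(B_6[\gcd(m,4)])$. By \eqref{eqn:km}, this has dimension $1$, $15$ or $120$. The second and third summands are fixed if $3 \mid m$ and have no invariants otherwise. The fourth is fixed if $6 \mid m$. Otherwise the $m$th powers of half twists generate at least one factor of $S_6 \times \Sp_4(\Z/3)$, and it has no invariants. Adding these dimensions gives the table.
\end{proof}

\begin{remark}
The other cases of the conjecture of Kordek and Margalit are as follows. The group $B_4[m]$ surjects onto a finite-index subgroup of the level $m$ subgroup of $\SL_2(\Z)$, so $b_1(B_4[m])$ is unbounded. For odd $n \geq 7$, boundedness is \cite[Corollary 3]{LuoWatanabeFinite}. For even $n \geq 8$, the group $B_n[m]/\BI_n$ has finite index in the stabilizer of a primitive vector in $\Sp_n(\Z)$ \cite[Theorem 3.3]{BrendleMargalit}. As in the proof of Lemma \ref{lemma:detect}, it has finite abelianization. Thus $b_1(B_n[m]) \leq b_1(\BI_n)$, which is finite by \cite[Corollary 3]{LuoWatanabeFinite}.
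\end{remark}

\end{document}
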